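\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Counting partial Hadamard matrices down to the $n\log n$ threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
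We determine the number of $n\times m$ partial Hadamard matrices, with relative error $O(n^2/m^2)$, for every multiple $m$ of four with $m\ge C_0n\log n$. The formula fails for $2n\le m\le(\frac14-\eta)n\log_2n$, so its range is optimal up to the constant $C_0$. The best earlier result, due to Davis, requires $m\ge Cn^3$.
\end{abstract}

\section{Introduction}

Whether a square sign matrix with orthogonal rows exists in every order divisible by four is Hadamard's long-standing problem; see \cite{Hor}. Its rectangular relaxation concerns \emph{partial Hadamard matrices}, the matrices $Y\in\{\pm1\}^{n\times m}$ with $YY^\top=mI$. Throughout, $m$ is a multiple of four, which is necessary once $n\ge3$. Existence is understood to first order: Young \cite{You} constructs such matrices with $n=m-O(m^{3/4})$. Much less is known about their number $N_{n,m}$.

Put $d=\binom n2$ and $A_{n,m}=2^{nm+2d-n+1}(2\pi m)^{-d/2}$. Three works compare $N_{n,m}$ with this Gaussian approximation.
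\begin{enumerate}[label=(\roman*),nosep]
\item De Launey and Levin \cite{DL} proved $N_{n,m}\sim A_{n,m}$ for fixed $n$. As explained in \cite{Dav}, their argument covers $m/n^{12}\to\infty$.
\item Canfield, in unpublished work described in \cite{Dav}, reached $m/n^4\to\infty$.
\item Davis \cite{Dav} reached $m/n^3\to\infty$. For $m\ge Cn^3$ he found the first correction $-\binom n3/(2m)$ to the ratio, and he left the range below $n^3$ open.
\end{enumerate}

Below the cubic scale a different main term is needed. Define
\begin{equation}\label{eq:B}
B_{n,m}=2^{nm}\prod_{k=1}^{n-1}\left[2^{2k-1}\cdot\frac{\Gamma(m/2)}{\pi^{k/2}m^k\,\Gamma((m-k)/2)}\cdot\exp\Big(\frac{k}{2(m-k)}\Big)\right].
\end{equation}

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that, for all $n\ge2$ and all multiples $m$ of four with $m\ge C_0n\log n$,
\[
N_{n,m}=\Big(1+O\Big(\frac{n^2}{m^2}\Big)\Big)B_{n,m}.
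\]
\end{theorem}

The $k$th bracket in \eqref{eq:B} approximates the probability that a random sign vector $x$ is orthogonal to $k$ given orthogonal rows $Y$. Its first factor is the covolume of a lattice containing $Yx$. The second is the density of $Yx$ at the origin when $x$ is uniform on the sphere of radius $\sqrt m$. The third corrects for the difference between the cube and the sphere.

\begin{corollary}\label{cor:expand}
In the range of Theorem~\ref{thm:main},
\[
\log\frac{N_{n,m}}{A_{n,m}}=-\frac{\binom n3}{2m}-\frac{\binom n2}{4m}-\frac{n^4}{48m^2}+O\Big(\frac{n^3}{m^2}+\frac{n^5}{m^3}\Big).
\]
In particular, if $m/n^3\to\Theta$ for any $\Theta>0$, then $N_{n,m}/A_{n,m}\to e^{-1/(12\Theta)}$.
\end{corollary}

For $n=2$ and $n=3$ the corrections are $-1/(4m)$ and $-5/(4m)$, in agreement with the exact counts $2^m\binom m{m/2}$ and $2^mm!/((m/4)!)^4$. The logarithm in Theorem~\ref{thm:main} cannot be removed.

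\begin{proposition}\label{prop:sharp}
Fix $\eta>0$. If $n\to\infty$ and $2n\le m\le(\frac14-\eta)n\log_2n$, then $B_{n,m}\to0$, and $N_{n,m}/B_{n,m}$ does not tend to $1$.
\end{proposition}

We do not determine the constant at which the formula begins to hold, and our $C_0$ is large.

\subsection{Proof overview}

We build the matrix one row at a time. For a partial Hadamard matrix $Y$ with $k$ rows, let $Z(Y)=\Prb(Yx=0)$, where $x$ is uniform on $\{\pm1\}^m$. This is a $k$-dimensional Fourier integral of a product of cosines.

\paragraph{Core.} Near the origin the integrand is positive and log-concave. We extend it to a log-concave function on $\R^k$, with integral $M(Y)$. Appending a row $y$ multiplies $M(Y)$ by a one-dimensional integral $p(y)$. The final count contains about $n^2/2$ such factors, so we need the mean of $\log p(y)$ to accuracy $O(m^{-2})$. This mean is governed by the second and fourth cumulant tensors of a random solution of $Yx=0$. We compare them with explicit tensors, and the discrepancies $\Delta$ and $K$ enter only through their squared norms. Upper bounds on $\Delta$ and $K$ therefore suffice (Section~\ref{sec:core}).

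\paragraph{Off-core.} We must show that $Z(Y)\approx M(Y)$ for a typical partial Hadamard matrix. Such matrices form a fraction of roughly $m^{-n^2/4}$ of all sign matrices, so estimates for independent entries do not transfer directly. There are two obstructions. The first is witnessed by a single row lying in an exponentially small set. The second is the presence of $\rho$ orthogonal vectors in the row space that put substantial mass on few coordinates. This can inflate the count by $m^{O(\rho n)}$, but it costs a factor $e^{-c\rho m}$ (Section~\ref{sec:off}).

\paragraph{Assembly.} Under the uniform measure the rows are exchangeable, and each is a uniform solution of the equations imposed by the others. This controls $\Delta$ and $K$. The chain rule for entropy then converts the estimates into a count (Section~\ref{sec:main}).

\subsection{Comparison with prior work}

The works \cite{DL,Dav} treat the columns as the steps of a random walk and estimate one integral of dimension $\binom n2$. The same viewpoint underlies the design counts of Kuperberg, Lovett and Peled \cite{KLP} and Montgomery \cite{Mon}. For partial Hadamard matrices that integrand has a cubic phase, which Davis identifies as the obstacle at $m\asymp n^3$. Our integrals have no phase on the core. The lattice in \eqref{eq:fourier} below is the one-row version of the lattice of \cite{DL}.

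Adding rows one at a time was used for upper bounds in \cite{DL} and by Ferber, Jain and Zhao \cite{FJZ}, who apply inequalities of Hal\'asz type \cite{Hal}. Several other ingredients have precedents. Counting by the entropy chain rule follows Radhakrishnan \cite{Rad}. Periodic weights with nonnegative Fourier coefficients are used as in Banaszczyk \cite{Ban}. Derivative bounds obtained from coupled Langevin dynamics appear in Mackey and Gorham \cite{MG}. Lemma~\ref{lem:poly} is a fixed-moment inequality in the style of Adamczak and Wolff \cite{AW}.

\subsection{Notation and preliminaries}

\paragraph{Notation.} Put $\alpha=1/(C_0\log m)$. From now on every matrix has at most $\alpha m$ rows; after enlarging $C_0$, this covers the range of Theorem~\ref{thm:main}. We will fix absolute constants $R,\eps,\delta_0,\kappa,r_0$ in this order, and then take $C_0$ large, which also makes $m$ large. Constants $c,C$ and implied constants never depend on $C_0$. A quantity is \emph{negligible} if it is $O(m^Ce^{-c/\alpha})=O(m^{C-cC_0})$. This includes $e^{-cm}$.

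Let $\HH_k$ be the set of $k\times m$ partial Hadamard matrices; $\HH_0$ consists of the empty matrix. For $Y\in\HH_k$ with rows $y_1,\dots,y_k$, let $Y_l$ consist of the first $l$ rows and let $Y^{(a)}$ omit row $a$. Let $V$ be the row space, $\Pi=Y^\top Y/m$ the projection onto it, $Q=I-\Pi$, and $\gamma=m/(m-k)$. Note that $\Pi_{jj}=k/m$ and $Q_{jj}=1/\gamma$. If $Z(Y)>0$, let $\mu_Y$ be the uniform law on $\{x\in\{\pm1\}^m:Yx=0\}$.

We write $|T|$ for the Euclidean (Frobenius) norm of a vector or tensor, $T[\,\cdot\,]$ for contraction on some of its legs, $T[y^s]=T[y^{\otimes s}]$, and $\Tr T=T[I]$. A tensor of bounded order is \emph{tame} if, for every division of its legs into two nonempty sets, the resulting matrix has operator norm $O(1)$. If $T$ is tame and has a leg of dimension $m$, then $|T|=O(\sqrt m)$. Contracting some, but not all, legs of a tame tensor with legs of $T'$ gives a tensor of norm $O(|T'|)$. A law on $\{\pm1\}^m$ is \emph{tame} if it is symmetric and its cumulant tensors of orders $2,\dots,R$ are tame.

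\paragraph{Standard analytic tools.} See \cite{Led} for (i)--(iii), \cite{AW} for the Gaussian $L^p$ bound, \cite[Theorem~5.5.4]{HJ} for (iv), and \cite[Theorem~1]{DK} for (v).

\begin{lemma}\label{lem:tools}
\begin{enumerate}[label=(\roman*),nosep]
\item (Pr\'ekopa--Leindler.) If $G,H\ge0$ satisfy $G(x)G(x')\le H(\frac{x-x'}2)^2$ for all $x,x'$, then $\int G\le\int H$. Marginals of log-concave functions are log-concave.
\item Under a density proportional to $e^{-\Psi}$ on a convex set, with $\nabla^2\Psi\succeq cI$, one has $\operatorname{Var}\phi\le c^{-1}\E|\nabla\phi|^2$, and $\Prb(|\phi-\E\phi|>t)\le2e^{-ct^2/2}$ for $1$-Lipschitz $\phi$. Under a standard Gaussian law, $\|\phi-\E\phi\|_{L^p}\le C_p\|\nabla\phi\|_{L^p}$ for $p\ge2$.
\item All but a fraction $e^{-\eta^2m/2}$ of $\{\pm1\}^m$ lies within Hamming distance $\eta m$ of any set of density at least $1/2$.
\item The singular values of an entrywise product of two matrices are weakly majorized by the products of their ordered singular values.
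\item If $\Psi$ is strongly convex with Lipschitz gradient and the $\xi_i$ are independent standard Gaussian vectors, the law of $h_{i+1}=h_i-\eta\nabla\Psi(h_i)+\sqrt{2\eta}\,\xi_i$ converges in Wasserstein distance to the law proportional to $e^{-\Psi}$, as $\eta\to0$ and $i\eta\to\infty$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Polynomial moments]\label{lem:poly}
Let $y$ have a tame law, and let $P$ be a polynomial of degree at most $s$ with values in a Euclidean space. If $p$ is even and $ps\le R$, then
$\|P(y)-\E P(y)\|_{L^p}\le C\sum_{j=1}^s|\E\nabla^jP(y)|$.
\end{lemma}

\begin{proof}
By Minkowski's inequality in $L^{p/2}$ we may assume $P$ is scalar. Define Wick products by ${:}e^{\ip by}{:}=e^{\ip by}/\E e^{\ip by}$. Then $P(y)=\sum_j{:}T_j[y^j]{:}/j!$ with $T_j=\E\nabla^jP(y)$. By the diagram formula \cite{GS}, the $p$th moment of ${:}T[y^j]{:}$ is a sum over partitions of the legs of $p$ copies of $T$. No block lies inside one copy, and each block is contracted with a cumulant tensor.

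Absorb each cumulant tensor into the first copy of $T$ that it meets. By tameness this multiplies the norm of that copy by $O(1)$. What remains is a contraction of $p$ tensors in which no tensor is joined to itself. By Cauchy--Schwarz it is at most the product of their norms.
\end{proof}

\section{Core}\label{sec:core}

This section introduces the log-concave model, bounds its derivatives, and computes the effect of one new row. All statements here hold for every $Y\in\HH_k$.

\subsection{The log-concave model}

For $k\ge1$ let $\Lambda=\frac\pi2\{z\in\Z^k:\sum z_a\text{ is even}\}$. Two orthogonal rows agree in $m/2$ positions, and $m/2$ is even. Checking generators therefore gives $Y^\top\lambda\in\pi\Z^m$ and $\ip{Y^\top\lambda}x\in2\pi\Z$ for all $\lambda\in\Lambda$ and $x\in\{\pm1\}^m$. The torus $\TT=\R^k/\Lambda$ has volume $1/a_k$, where $a_k=2^{2k-1}(2\pi)^{-k}$. For uniform $x$ and any function $\phi$,
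\begin{equation}\label{eq:fourier}
\E[\phi(x)\one_{Yx=0}]=a_k\int_\TT\E\big[\phi(x)e^{i\ip{Y^\top\theta}x}\big]\,d\theta .
\end{equation}
For $\phi=1$ the integrand is $\prod_j\cos(Y^\top\theta)_j$.

Fix a smooth even function $\chi$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For small $\eps$ set
\[
U(x)=\tfrac{x^2}2+\chi(x/\eps)\big(-\log\cos x-\tfrac{x^2}2\big),\qquad u(x)=U'(x)-x,\qquad \UU(g)=\sum_jU(g_j).
\]
All derivatives of $u$ are bounded, $|u'|\le1/2$, and $|u''|\le C\eps$ with $C$ independent of $\eps$. Scalar functions act on vectors coordinatewise. Define
\[
M(Y)=a_k\int_{\R^k}e^{-\UU(Y^\top\theta)}d\theta,\qquad
e^{-\Phi(b)}=\frac{a_k}{M(Y)}\int_{\R^k}e^{-\UU(b+Y^\top\theta)}d\theta\quad(b\in\R^m).
\]
For $k=0$ this means $M=1/2$ and $\Phi=\UU$. The function $\Phi$ is even and $\Phi(b)=\Phi(Qb)$. Moreover
\begin{equation}\label{eq:hess}
\tfrac12Q\preceq\nabla^2\Phi\preceq2Q .
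\end{equation}
The lower bound is Lemma~\ref{lem:tools}(i) applied to the convex function $\UU(g)-|g|^2/4$. The upper bound holds because $\nabla^2\Phi$ is an average of $\nabla^2\UU$ minus a covariance. Appending a row $y$ multiplies $M(Y)$ by
\begin{equation}\label{eq:p}
p(y)=\frac2\pi\int_\R e^{-\Phi(\tau y)}d\tau\asymp m^{-1/2}.
\end{equation}
We write $\sigma=\tau\sqrt m$ throughout. We will compare $p(y)$ with
\begin{equation}\label{eq:pbar}
\bar p_k=\frac{4\,\Gamma(\frac{m-k}2)}{m\sqrt\pi\,\Gamma(\frac{m-k-1}2)}\,e^{\frac{m}{2(m-k)(m-k-1)}}
=\frac4{\sqrt{2\pi\gamma m}}\exp\Big(-\frac{3\gamma-2\gamma^2}{4m}+O(m^{-2})\Big),
\end{equation}
where the second form is Stirling's formula. By telescoping, the $k$th bracket in \eqref{eq:B} equals $\frac12\prod_{l<k}\bar p_l$.

For $0\preceq\Sigma\preceq30\alpha I$, give $(h,\zeta)\in V\times\R^m$ the density proportional to $e^{-\UU(g)-|\zeta|^2/2}$, where $g=h+\Sigma^{1/2}\zeta$. Let $\nu_\Sigma$ be the law of $g$. The density is even, its negative logarithm has Hessian at least $I/4$, and $g_j$ is a linear functional of norm $O(\sqrt\alpha)$. By Lemma~\ref{lem:tools}(ii), $\nu_\Sigma$ has Poincar\'e constant $O(1)$, and
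\begin{equation}\label{eq:escape}
\nu_\Sigma(|g|_\infty\ge\eps)\text{ is negligible.}
\end{equation}
By Cauchy--Schwarz, so is the integral over this event of any function bounded by $(m+|g|)^C$.

Finally put
\[
\Phi_r=\nabla^r\Phi(0),\qquad D=\sum_j(Qe_j)^{\otimes4},\qquad \Delta=\Phi_2-\gamma Q,\qquad K=\Phi_4-2\gamma^4D.
\]
The tensor $D$ is tame, $\|\Delta\|_{\rm op}\le2$, and $\Delta=K=0$ when $k=0$.

\begin{lemma}[Diagonal identities]\label{lem:diag}
Up to negligible errors,
\begin{gather*}
\tr\Delta=0,\qquad \Tr\Phi_4=2\Phi_2^2,\qquad (\Tr\Phi_6)[b^4]=8\Phi_4[b^3,\Phi_2b],\\
|\Phi_4|^2=4\gamma^4m+O(|K|^2+|\Delta|^2).
\end{gather*}
\end{lemma}

\begin{proof}
The function $\omega=1+U'^2-U''$ vanishes on $[-\eps,\eps]$, and $(\partial_j^2+1)e^{-\UU}=\omega(g_j)e^{-\UU}$. By \eqref{eq:escape}, the identity $\partial_j^2\Phi=1+(\partial_j\Phi)^2$ holds at $0$ to any fixed order, up to negligible errors. Its terms of degree $0$ and $2$ give $(\Phi_2)_{jj}=1$ and $\Phi_4[e_j^2]=2(\Phi_2e_j)^{\otimes2}$. Summing its terms of degree $0$, $2$ and $4$ over $j$ gives the first three claims.

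Next, $\ip{\Phi_4}D=\sum_j\Phi_4[e_j^4]=2m$ and $|D|^2=m\gamma^{-4}+\sum_{i\ne j}Q_{ij}^4$. Expanding $|K|^2$ yields
\[
|\Phi_4|^2=4\gamma^4m+|K|^2-4\gamma^8\sum_{i\ne j}Q_{ij}^4 .
\]
For $i\ne j$ we have $D[e_i^2,e_j^2]\ge2\gamma^{-2}Q_{ij}^2$. Hence
\[
-K[e_i^2,e_j^2]\ge4\gamma^2Q_{ij}^2-2(\gamma Q_{ij}+\Delta_{ij})^2\ge Q_{ij}^2-6\Delta_{ij}^2 ,
\]
and so $\sum_{i\ne j}Q_{ij}^4=O(|K|^2+|\Delta|^2)$.
\end{proof}

\begin{lemma}[Gaussian smoothing]\label{lem:smooth}
If $0<\lambda\le12\alpha$ and $b\sim N(0,\lambda(\gamma I+\Delta))$, then $\E e^{-\Phi(b)}\le2e^{-\lambda\gamma m/2}$.
\end{lemma}

\begin{proof}
Let $J(\Sigma)=\log\E_{b\sim N(0,\Sigma)}e^{-\Phi(b)}$. For a symmetric matrix $A$ put $\mathcal D_A=\sum A_{ij}\partial_i\partial_j$ and
\[
q_A=e^{\UU}\mathcal D_Ae^{-\UU}=\ip{U'(g)}{AU'(g)}-\sum_jA_{jj}U''(g_j).
\]
The heat equation gives the directional derivatives of $J$, with expectations under $\nu_\Sigma$:
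\[
\partial_AJ=\tfrac12\E q_A,\qquad
4\,\partial_A\partial_{A'}J=\operatorname{Cov}(q_A,q_{A'})+\E\big[\mathcal D_Aq_{A'}-2\ip{AU'(g)}{\nabla q_{A'}}\big].
\]
Since $q_I=-m+\sum_j\omega(g_j)$, both $\partial_IJ+m/2$ and $\partial_\Delta\partial_IJ$ are negligible.

The vector $U'(g)$ is centered and Lipschitz, so $\E|\Delta U'(g)|^2=O(|\Delta|^2)$ by the Poincar\'e inequality. Writing $U_j=U(g_j)$, we have
\begin{gather*}
\partial_jq_\Delta=2U_j''(\Delta U')_j-\Delta_{jj}U_j''',\\
\mathcal D_\Delta q_\Delta=2\sum_{i,j}\Delta_{ij}^2U_i''U_j''+2\sum_j\Delta_{jj}U_j'''(\Delta U')_j-\sum_j\Delta_{jj}^2U_j''''.
\end{gather*}
A second use of the Poincar\'e inequality gives $\partial_\Delta^2J=O(|\Delta|^2)$. At $\Sigma=0$ we have $\E q_\Delta=-\ip\Delta{\Phi_2}$, which is $-|\Delta|^2$ up to a negligible error.

Now move $\Sigma$ from $0$ to $\lambda\gamma I$, and then to $\lambda(\gamma I+\Delta)$. Up to a negligible error, the final value of $J$ is at most $-\lambda\gamma m/2-\lambda|\Delta|^2/2+C\lambda^2|\Delta|^2\le-\lambda\gamma m/2$.
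\end{proof}

\subsection{Derivative bounds}

We bound the derivatives of $\Phi$ by differentiating a Markov chain. Let $g_0=Qb$ and $g_{i+1}=g_i-\eta\Pi U'(g_i)+\sqrt{2\eta}\,\Pi\xi_i$, where $0<\eta<1$ and $\xi=(\xi_i)$ is independent Gaussian noise. Solving the linear part gives
\begin{equation}\label{eq:duhamel}
g_i=Qb+G_i-\sum_{i'<i}\eta(1-\eta)^{i-1-i'}\,\Pi u(g_{i'}),
\end{equation}
where $G_i$ is linear in $\xi$ with operator norm at most $2$. Lemma~\ref{lem:tools}(v), applied on $V$, gives
\begin{equation}\label{eq:limit}
\nabla\Phi(b)=Qb+\lim Q\,\E u(g_i)\qquad(\eta\to0,\ i\eta\to\infty).
\end{equation}
All bounds below are uniform in $\eta$ and $i$.

View a derivative $\partial g_i$ with respect to $(b,\xi)$ as a matrix with $m$ rows. Let $T\odot T'$ be the matrix whose $j$th row is $T_j\otimes T'_j$. The chain rule reads $\partial u(g_i)=u'(g_i)\odot\partial g_i+\RR_i$. Here $\RR_i$ is the sum, over partitions of $\partial$ into $q\ge2$ parts, of
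\[
u^{(q)}(g_i)\odot\partial_1g_i\odot\dots\odot\partial_qg_i .
\]
Call a norm \emph{admissible} if left multiplication by a possibly random contraction does not increase it. The weights in \eqref{eq:duhamel} sum to at most one, and $|u'|\le1/2$. Therefore $\|\nabla g_i\|_{\rm op}\le6$, and for derivatives of order at least two and any admissible norm,
\begin{equation}\label{eq:contract}
\sup_i\|\partial g_i\|\le2\sup_i\|\RR_i\| .
\end{equation}

\begin{lemma}[Tameness]\label{lem:tame}
For each fixed $r\ge2$, the tensor $\nabla^r\Phi(b)$ is tame, uniformly in $Y$ and $b$. The limit \eqref{eq:limit} may be differentiated in $b$.
\end{lemma}

\begin{proof}
The operation $\odot$ preserves tameness. To see this, divide the legs of $T\odot T'$ into inputs and outputs, with the row index an output. If both factors have an input leg, the resulting matrix is a submatrix of a tensor product of bounded matrices. If $T'$ has none, its norm is at most $\max_j|T'_j|=O(1)$ times that of the corresponding matrix of $T$.

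The maximum of these operator norms over all divisions is admissible. By \eqref{eq:contract} and induction, all derivatives of $g_i$ and of $u(g_i)$ are tame. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

For a sign vector $y\in V^\perp$ write $v_s=\partial_\tau^sg_i(\tau y)$, suppressing the index $i$. Thus $|v_1|\le6\sqrt m$. A random $y$ is always independent of the noise.

\begin{lemma}[Quartic bound]\label{lem:quartic}
Let $\tilde\mu$ be a measure on the sign vectors in $V^\perp$ with $\int e^{\ip zy}d\tilde\mu\le e^{|z|^2}$ for all $z\in\R^m$. Then, for all $q\ge1$,
\[
\|\partial_\tau^4\Phi(\tau y)\|_{L^q(\tilde\mu)}\le Cm(q+\log m)e^{C|\sigma|}.
\]
\end{lemma}

\begin{proof}
Let $\|v\|_{q,p}$ be the supremum over $i$ of the $L^q$ norm, in $y$ and $\xi$, of $|v|_{\ell^p}$. For $p=2$ the bound \eqref{eq:contract} applies, and it gives
\[
\|v_2\|_{q,2}\le C\sqrt m\,\|v_1\|_{q,\infty},\qquad \|v_3\|_{q,2}+\|\partial_\tau^3u(g_i)\|_{q,2}\le C\sqrt m\,\|v_1\|_{2q,\infty}^2 .
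\]
Since $\partial_\tau v_1=v_2$ and $|v_2|_\infty\le|v_2|$, Gronwall's inequality shows that $\|v_1\|_{2q,\infty}$ is at most $e^{C|\sigma|}$ times its value at $\tau=0$. There $v_1=Ay$, where $A$ depends only on the noise and $\|A\|_{\rm op}\le6$. Each coordinate of $Ay$ is sub-Gaussian, so that value is $O(\sqrt{q+\log m})$. Finally, $\partial_\tau^4\Phi(\tau y)=\lim\E_\xi\ip y{\partial_\tau^3u(g_i)}$, and we apply Fatou's lemma.
\end{proof}

Let $\Gamma=\Gamma(Y,y)\ge1$ be the least number such that $|\Delta y|\le\Gamma|\Delta|$ and
\begin{equation}\label{eq:Gamma}
\big|\nabla^{r+s}\Phi(\tau y)[y^s]\big|\le\Gamma\sqrt m\,e^{\sigma^2/100}\qquad(\tau\in\R,\ 1\le r\le4,\ 0\le s\le5,\ r+s\ge2).
\end{equation}
(From here on the Gamma function no longer appears.) Tameness alone gives $\Gamma\le m^C$.

\begin{lemma}[Generic directions]\label{lem:generic}
If $R$ is large enough and $\eps$ small enough, then $\E\Gamma^{10}=O(1)$ whenever $y$ has a tame law supported in $V^\perp$.
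\end{lemma}

\begin{proof}
For even $p$, and for random vectors $v$ and random matrices $T$ with $m$ rows, put
\[
\|v\|_p=\sup_i\Big(\tfrac1m\E\sum_j|v_j|^p\Big)^{1/p},\qquad \|T\|_p=\sup_i\Big(\tfrac1m\E\tr(TT^\top)^{p/2}\Big)^{1/p}.
\]
The matrix norm is admissible, and it dominates the vector norm of the list of row lengths $|T_j|$. H\"older's inequality for Schatten norms gives $\|v\odot T\|_p\le\|v\|_{2p}\|T\|_{2p}$. The Gram matrix of $T\odot T'$ is the entrywise product of the Gram matrices, so Lemma~\ref{lem:tools}(iv) gives $\|T\odot T'\|_p\le\|T\|_{2p}\|T'\|_{2p}$.

Let $T_{s,j}=\partial_\tau^s\nabla^jg_i(\tau y)$ for $j\ge1$, where $\nabla$ is the derivative in $(b,\xi)$. Write $\mathcal P_s$ for any bound that is a polynomial in $\|v_1\|_{p'},\dots,\|v_s\|_{p'}$, for some $p'$ depending on $p$ and on the orders of the derivatives. By \eqref{eq:contract} and induction,
\begin{equation}\label{eq:T}
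\|T_{s,j}\|_p\le\mathcal P_s,\qquad \|T_{s,1}\|_p\le C\eps\|v_s\|_p+\mathcal P_{s-1}.
\end{equation}
In the second bound $C$ does not depend on $\eps$, because the only term of $\RR_i$ containing $v_s$ is $u''(g_i)\odot v_s\odot T_{0,1}$. We need only $s\le6$ and $j\le6$. Thus the inductions in this proof involve finitely many exponents, and we choose $R$ and $\eps$ to suit all of them.

\emph{At $\tau=0$.} Here $v_s=\nabla_b^sg_i(0)[y^s]$ is a polynomial in $y$. Its $j$th derivative in $y$ is a constant multiple of a block of columns of $T_{s-j,j}$. Lemma~\ref{lem:poly}, applied to each coordinate, gives $\|v_s-\E_yv_s\|_p\le\mathcal P_{s-1}$.

The vector $g_i$ is odd in $(b,\xi)$, so $v_s$ is odd in $(y,\xi)$ and has mean zero. The Gaussian bound in Lemma~\ref{lem:tools}(ii) gives $\|\E_yv_s\|_p\le C_p\|T_{s,1}\|_p$. Hence $\|v_s\|_p\le CC_p\eps\|v_s\|_p+\mathcal P_{s-1}$. For small $\eps$, induction on $s$ gives $\|v_s\|_p=O(1)$.

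\emph{General $\tau$.} Apply \eqref{eq:contract} to $v_{s+1}$ in the admissible norm $m^{-1/p}(\E|v|^p)^{1/p}$, which dominates the normalized $\ell^p$ norm above. For the term containing $v_s$ use $|v_1\odot v_s|\le6\sqrt m\,|v_s|_{\ell^p}$. For the other terms use $|v|\le m^{1/2-1/p}|v|_{\ell^p}$. This gives
\[
\|\partial_\tau v_s\|_p=\|v_{s+1}\|_p\le C\sqrt m\,\big(\|v_s\|_p+\mathcal P_{s-1}\big).
\]
By Gronwall's inequality and induction, $\|v_s\|_p\le Ce^{C|\sigma|}$.

Now \eqref{eq:T}, the chain rule and \eqref{eq:limit} show that $H(\sigma)=m^{-1/2}\nabla^{r+s}\Phi(\tau y)[y^s]$ has $L^{10}$ norm at most $Ce^{C|\sigma|}$ for $s\le6$. For $s\le5$ the same therefore holds for $H'(\sigma)$. Since
\[
\sup_\sigma|H|e^{-\sigma^2/100}\le\int(|H'|+|\sigma||H|)e^{-\sigma^2/100}d\sigma,
\]
this controls \eqref{eq:Gamma}. The bound on $|\Delta y|$ is Lemma~\ref{lem:poly} in degree one.
\end{proof}

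\subsection{Adding one row}

Write $O_*(a)$ for a quantity of norm $O(\Gamma^qa)$ with some $q\le10$. Put $\delta=\sqrt m\,|\Delta|$.

\begin{proposition}[One-row expansion]\label{prop:step}
Let $y\in V^\perp$ be a sign vector, put $\Theta=yy^\top-\gamma Q$, and use primes for the matrix obtained by appending $y$ to $Y$. Then
\begin{align}
\log p(y)&=\log\frac4{\sqrt{2\pi\gamma m}}-\frac{\Delta[y^2]}{2\gamma m}-\frac{\Phi_4[y^4]}{8\gamma^2m^2}+O_*\Big(\frac{1+\delta^2}{m^2}\Big),\label{eq:logp}\\
|K'|^2&\le|K|^2+\frac{\ip K{\Phi_6[\Theta]}}{\gamma m}+O_*\Big(\frac{1+|K|^2+\delta^2}m\Big),\label{eq:Kstep}\\
\delta'^2&\le\delta^2+\frac{\ip\Delta{K[\Theta]}}\gamma+\frac{C|K[\Theta]|^2}m+O_*\Big(\frac{1+\delta^2}m\Big).\label{eq:Dstep}
\end{align}
\end{proposition}

\begin{proof}
Let $v=\Phi_2[y^2]=\gamma m+\Delta[y^2]$, and note that $\Delta[y^2]=O_*(\delta)$. Let $\E_\tau$ denote the average with density proportional to $e^{-\Phi(\tau y)}$. By \eqref{eq:hess}, both $\Phi(\tau y)$ and $v\tau^2/2$ lie between $\sigma^2/4$ and $\sigma^2$. In pointwise estimates we may therefore omit factors $(1+|\sigma|)^Ce^{\sigma^2/25}$, which are integrable against $e^{-\sigma^2/4}$.

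\emph{The scalar expansion.} By \eqref{eq:Gamma}, $\Phi_4[y^4]=O_*(m)$ and
\[
\Phi(\tau y)=\tfrac12v\tau^2+\tfrac1{24}\Phi_4[y^4]\tau^4+O_*(m^{-2}).
\]
Integrating, we find
\[
p(y)=\frac4{\sqrt{2\pi v}}\Big(1-\frac{\Phi_4[y^4]}{8v^2}+O_*(m^{-2})\Big),\qquad \E_\tau\tau^2=\frac1{\gamma m}+O_*\Big(\frac{1+\delta}{m^2}\Big).
\]
The factor in parentheses is bounded above and below by \eqref{eq:p}, so \eqref{eq:logp} follows.

\emph{The tensors.} Let $P$ be the projection onto $y^\perp$, acting on every leg, and put $F_r=P\nabla^r\Phi(\tau y)$. We have $e^{-\Phi'(b)}\propto\int e^{-\Phi(b+\tau y)}d\tau$. Thus $\Phi'_r$ is the sum, over partitions of the $r$ legs into blocks $I_1,\dots,I_q$, of $(-1)^{q-1}$ times the joint $\tau$-cumulant of $F_{|I_1|},\dots,F_{|I_q|}$. Evenness of $\Phi$ and \eqref{eq:Gamma} give
\begin{align*}
F_1&=\tau P\Delta y+O_*(m^{-1}),& F_2&=P\big(\Phi_2+\tfrac12\tau^2\Phi_4[y^2]\big)+O_*(m^{-3/2}),\\
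F_3&=O_*(1),& F_4&=P\big(\Phi_4+\tfrac12\tau^2\Phi_6[y^2]\big)+O_*(m^{-1}).
\end{align*}
In particular, $F_1=O_*((1+\delta)/m)$ and $F_2-P\Phi_2=O_*(m^{-1/2})$. Also $F_1=O(1)$ by \eqref{eq:hess}.

\emph{Fourth order.} Every partition of four legs with $q\ge2$ now contributes $O_*((1+\delta)/m)$. By Lemma~\ref{lem:diag} and tameness,
\[
\Phi_6[y^2]=\gamma\Tr\Phi_6+\Phi_6[\Theta]=8\gamma^2\Phi_4+\Phi_6[\Theta]+O(|\Delta|+m^{-1}).
\]
Moreover $D'=PD$ and $\gamma'=\gamma+\gamma^2/m+O(m^{-2})$, so $\gamma'^4=\gamma^4(1+4\gamma/m)+O(m^{-2})$. Therefore
\[
K'=P\Big(\Big(1+\frac{4\gamma}m\Big)K+\frac{\Phi_6[\Theta]}{2\gamma m}\Big)+O_*\Big(\frac{1+\delta}m\Big).
\]
Since $\Phi_6[\Theta]=O_*(\sqrt m)$ and $P$ does not increase norms, squaring gives \eqref{eq:Kstep}.

\emph{Second order.} Here we use that $y$ is a sign vector:
\[
D[\Theta]=\sum_j(y_j^2-\gamma Q_{jj})(Qe_j)^{\otimes2}=0 .
\]
Hence $\Phi_4[y^2]=\gamma\Tr\Phi_4+K[\Theta]=2\gamma^3Q+K[\Theta]+O(|\Delta|+m^{-1})$. From $\Phi_2'=\E_\tau F_2-\E_\tau F_1^{\otimes2}$ and $Q'=PQ$ we obtain
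\[
\Delta'=P\Big(\Delta+\frac{K[\Theta]}{2\gamma m}\Big)-\mathcal N+O_*\Big(\frac{1+\delta}{m^{3/2}}\Big),\qquad \mathcal N=(\E_\tau\tau^2)(P\Delta y)^{\otimes2}.
\]
As $\|\Delta\|_{\rm op}\le2$, both $\ip{P\Delta}{\mathcal N}$ and $|\mathcal N|^2$ are $O(|\Delta y|^2/m)=O_*(\delta^2/m^2)$. Squaring and multiplying by $m$ gives \eqref{eq:Dstep}.
\end{proof}

\section{Off-core estimates}\label{sec:off}

This section shows that the model is accurate for all but an exponentially small fraction of partial Hadamard matrices. Put $S(g)=\sum_j\sin^2g_j$ and $s=1/50$. We often use $S(g+g')\le2S(g)+2S(g')$. Write $\BB(\theta)$ for the closed ball of radius $r_0$ around $\theta\in\TT$.

\subsection{Exceptional rows}

For $Y\in\HH_k$ let $\vartheta(b)$ be the average of $e^{-sS(b+Y^\top\theta)}$ over $\theta\in[0,2\pi]^k$, and let $\psi_Y(b)=\log(\vartheta(0)/\vartheta(b))$. Restricting to $|\theta_a|\le m^{-1/2}$ modulo $2\pi$ shows that $\vartheta(0)\ge m^{-k}\ge e^{-m/C_0}$.

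The function $e^{-s\sin^2x}$ has nonnegative Fourier coefficients, so $\psi_Y\ge0$. Also $\nabla^2\psi_Y\preceq2sI$. These two facts imply $|\nabla\psi_Y|^2\le4s\psi_Y$, so $\sqrt{\psi_Y}$ is $1$-Lipschitz.

Let $\|\tau\|$ be the distance from $\tau$ to $\frac\pi2\Z$, and put $\tau_0=r_0/\sqrt{\alpha m}$. For a small constant $c_1>0$, call a sign vector $y$ \emph{exceptional for $Y$} if
\[
\int_{\tau\in[0,2\pi],\ \|\tau\|\ge\tau_0}e^{-\psi_Y(\tau y)}d\tau>e^{-c_1/\alpha}.
\]
Call $Y$ \emph{regular} if no row $y_a$ is exceptional for $Y^{(a)}$.

\begin{lemma}[Exceptional rows are rare]\label{lem:exc}
For every $Y\in\HH_k$, at most $e^{-cm}2^m$ sign vectors are exceptional for $Y$.
\end{lemma}

\begin{proof}
If $k=0$, then $\psi_Y(\tau y)=sm\sin^2\tau$ and no vector is exceptional. If $k\ge1$, then $\psi_Y(\tau y)$ has period $\pi/2$ in $\tau$, because $\frac\pi2(y+y_1)\in\pi\Z^m$. So let $\tau_0\le|\tau|\le\pi/4$, and let $y$ be uniform. The identity
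\begin{equation}\label{eq:sin}
\sin^2(h\pm\tau)=\sin^2h+\cos2h\,\sin^2\tau\pm\tfrac12\sin2h\,\sin2\tau
\end{equation}
and the bound $\cosh x\le e^{x^2/2}$ give, for $h\in\R^m$,
\[
\E_ye^{-sS(h+\tau y)}\le\exp\big(-sS(h)-s\sin^2\tau\,(m-4S(h))\big).
\]
Suppose $|\tau|\le1/3$. The right side is at most $e^{-sS(h)}e^{-cm\tau^2}$ when $S(h)\le m/8$, and at most $e^{-sm/16}$ otherwise. If instead $|\tau|>1/3$, then $\sin^2(h_j+\tau)+\sin^2(h_j-\tau)\ge1/5$ for each $j$, so the left side is at most $e^{-cm}$.

In both cases, averaging over $h=Y^\top\theta$ yields $\E_ye^{-\psi_Y(\tau y)}\le2e^{-cm\tau^2}$. Since $m\tau^2\ge r_0^2/\alpha$ is large, at least half of all $y$ satisfy $\sqrt{\psi_Y(\tau y)}\ge c|\tau|\sqrt m$. Changing $\eta m$ signs changes $\sqrt{\psi_Y(\tau y)}$ by at most $2|\tau|\sqrt{\eta m}$. By Lemma~\ref{lem:tools}(iii), with a small constant $\eta$,
\[
\Prb_y\big(\psi_Y(\tau y)<cr_0^2/\alpha\big)\le e^{-cm}.
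\]
By Fubini's theorem and Markov's inequality, all but a fraction $e^{-cm}$ of the vectors $y$ have this inequality only on a set of $\tau$ of measure at most $e^{-cm}$. Such $y$ are not exceptional if $c_1$ is small.
\end{proof}

\begin{lemma}[Concentration on the torus]\label{lem:torus}
Let $Y\in\HH_k$ be regular, with $k\ge1$, and let $\nu_*$ be the law on $\TT$ with density proportional to $e^{-sS(Y^\top\theta)}$. Then $1-\nu_*(\BB(0))$ is negligible, and $\nu_*(\BB(\theta))\ge\frac12e^{-sS(Y^\top\theta)}$ for every $\theta$.
\end{lemma}

\begin{proof}
Lift $\nu_*$ to $[0,2\pi]^k$. The coordinate $\theta_a$ has density proportional to $e^{-\psi_{Y^{(a)}}(\tau y_a)}$. The integral of this function is at least $c/\sqrt m$, since $\psi_{Y^{(a)}}(\tau y_a)\le m\tau^2$. So, outside a set of negligible mass, all $\|\theta_a\|\le\tau_0$, and $\theta$ lies within $r_0$ of $\frac\pi2\Z^k$. Within $r_0$ of a point of $\frac\pi2\Z^k\setminus\Lambda$ we have $S(Y^\top\theta)\ge m/2$, and this region has mass at most $m^ke^{-sm/2}$. This proves the first claim.

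By \eqref{eq:sin}, $S(h+h')+S(h-h')\le2S(h)+2S(h')$. Symmetry of the ball and the arithmetic--geometric mean inequality then give $\nu_*(\BB(\theta))\ge e^{-sS(Y^\top\theta)}\nu_*(\BB(0))$.
\end{proof}

\subsection{Comparison with the model}

Let $h_T$ be the restriction of a vector $h$ to the coordinates in $T$. Let $\rho(Y)$ be the largest size of an orthonormal family in $V$ each of whose members has $|h_T|^2>\delta_0$ for some $T$ with $|T|\le\kappa m$. Appending rows does not decrease $\rho$. If $W$ is the span of a largest family and $P_W$ is the projection onto it, then
\begin{equation}\label{eq:spread}
|h_T|\le\sqrt{\delta_0}\,|h|+|P_Wh|\qquad(h\in V,\ |T|\le\kappa m).
\end{equation}
We fix $\delta_0$ in the next proof. We then choose $\kappa$ so small that $\binom m{\lfloor\kappa m\rfloor}5^{\kappa m}\le e^{\delta_0m/200}$, and $r_0$ so small that $100r_0^2\le\kappa\eps^2$. Call $Y$ \emph{good} if it is regular and $\rho(Y)=0$.

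We will majorize the integrand of \eqref{eq:fourier} using
\[
f(x)=\max(|\cos x|,2^{-1/2}),\qquad F(g)=\prod_jf(g_j)\le e^{-S(g)/3}.
\]
The \emph{core} is the set $\mathcal C=\{\theta\in\BB(0):|Y^\top\theta|_\infty<\eps\}$.

\begin{proposition}[Off-core bound]\label{prop:compare}
Let $Y\in\HH_k$ be regular, with $k\ge1$ and $\rho=\rho(Y)$. If $b\sim N(0,\Sigma)$ with $0\preceq\Sigma\preceq30\alpha I$, then
\begin{equation}\label{eq:compare}
a_k\,\E_b\int_\TT F(b+Y^\top\theta)\,d\theta\le m^{2\rho+1}M(Y)\,\E_be^{-\Phi(b)} .
\end{equation}
If $Y$ is good, then $a_k\int_{\TT\setminus\mathcal C}F(Y^\top\theta)\,d\theta$ is a negligible multiple of $M(Y)$.
\end{proposition}

\begin{proof}
Write $h=Y^\top\theta$ and $b=\Sigma^{1/2}\zeta$, with $\zeta$ standard Gaussian. Put $\mathcal M=\E_b\int_{\R^k}e^{-\UU(b+h)}d\theta$, so that $a_k\mathcal M=M(Y)\E_be^{-\Phi(b)}$. From $\UU(b+h)\le2|b|^2+2|h|^2$ we get $\mathcal M\ge e^{-Cm/C_0}$.

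Put $\eps_1=C_0^{-1/2}$, and call $\theta$ \emph{relevant} if $S(h)\le\eps_1m$. The event $|b|^2>\eps_1m/8$ has probability at most $e^{-c\eps_1m}$. Outside it, an irrelevant $\theta$ has $S(b+h)\ge\eps_1m/4$. As $\TT$ has volume at most $2^{k+1}$, both regions contribute a negligible multiple of $\mathcal M$. So we may restrict to relevant $\theta$ and to $|b|\le r_0\sqrt m$.

\emph{A two-point inequality.} Choose a smooth even function $U_+$ that equals $-\log\cos$ on $[-\eps,\eps]$, is at most $-\log\cos$ on $[-2\eps,2\eps]$, and equals $-1$ elsewhere. Then
\begin{equation}\label{eq:twopoint}
f(z+x)f(z-x)\le\exp\big(-2U_+(x)-4s\sin^2z\big)\qquad(x,z\in\R).
\end{equation}
This is clear if $|x|\ge2\eps$. If $|x|<2\eps$ and $z$ is within $\pi/8$ of $\pi\Z$, the left side equals $\cos^2x-\sin^2z$. In the remaining case it is at most $\cos^2(\pi/10)<e^{-4s}\cos^2(2\eps)$, since $\eps$ is small.

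\emph{The central slab.} Put $\UU_+(g)=\sum_jU_+(g_j)$, and let
\[
\mathcal M_+=\E_b\int e^{-\UU_+(b+h)}\,\one\{|\theta|\le r_0,\ |P_Wh|\le1,\ |b|\le r_0\sqrt m\}\,d\theta .
\]
We claim that $\mathcal M_+\le C\mathcal M$. The domain is convex and symmetric. At each of its points, the set $T=\{j:|b_j+h_j|>\eps\}$ has at most $4r_0^2m/\eps^2\le\kappa m$ elements.

Insert the factor $e^{-C_1|P_Wh|^2}$, which changes the integral by a bounded factor. In a direction $(\dot h,\dot\zeta)$, with $\dot g=\dot h+\Sigma^{1/2}\dot\zeta$, the Hessian of the negative logarithm of the density is at least
\[
|\dot g|^2-C|\dot g_T|^2+2C_1|P_W\dot h|^2+|\dot\zeta|^2 .
\]
By \eqref{eq:spread}, this is at least $\frac14(|\dot h|^2+|\dot\zeta|^2)$ once $\delta_0$ is small and $C_1$ is large in terms of $\eps$. As in \eqref{eq:escape}, all but a negligible fraction of the integral comes from $|b+h|_\infty<\eps$. There $\UU_+=\UU$, which proves the claim.

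\emph{Covering the relevant set.} Lift a ball of radius $5r_0$ in $\TT$ to $\R^k$. Divide it into at most $m^\rho$ \emph{slabs}, on each of which $P_Wh$ has diameter at most $1$. Suppose two relevant points lie in one slab, and let $h$ be the image of their difference. Then $S(h)\le4\eps_1m$, and $T=\{j:|h_j|>1\}$ has at most $100r_0^2m\le\kappa m$ elements. By \eqref{eq:spread},
\[
|h|^2\le2S(h)+|h_T|^2\le8\eps_1m+2\delta_0|h|^2+2 .
\]
Thus the two points are at distance less than $r_0$.

Let $\theta_0=0,\theta_1,\dots$ be a maximal $r_0$-separated set of relevant points. The balls $\BB(\theta_i)$ cover the relevant set, and each ball of radius $5r_0$ contains at most $m^\rho$ of the $\theta_i$. Let $\phi_i$ minimize $S(Y^\top\theta)$ on $\BB(\theta_i)$, with minimum $S_i$. The balls $\BB(\phi_i)$ overlap with multiplicity at most $m^\rho$, so Lemma~\ref{lem:torus} gives
\begin{equation}\label{eq:peaks}
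\sum_ie^{-sS_i}\le2m^\rho .
\end{equation}
If $\rho=0$, the balls $\BB(\phi_i)$ with $i\ne0$ are disjoint from one another and from $\BB(0)$. In that case $\sum_{i\ne0}e^{-sS_i}$ is negligible.

\emph{Each slab.} Let $G(\theta,\zeta)=F(b+h)e^{-|\zeta|^2/2}$, restricted to one slab of $\BB(\theta_i)$ and to $|b|\le r_0\sqrt m$. Take two points of this set. Denote their midpoint by bars and half their difference by hats. By \eqref{eq:twopoint}, the product of the two values of $G$ is at most
\[
\exp\big(-2\,\UU_+(\hat b+\hat h)-|\hat\zeta|^2\big)\exp\big(-4sS(\bar b+\bar h)-|\bar\zeta|^2\big).
\]
The second factor is at most $e^{-2sS(\bar h)}\le e^{-2sS_i}$, and $(\hat\theta,\hat\zeta)$ lies in the domain defining $\mathcal M_+$. By Lemma~\ref{lem:tools}(i), the slab contributes at most $e^{-sS_i}\mathcal M_+$. Summing over slabs and using \eqref{eq:peaks} proves \eqref{eq:compare}.

Finally, let $\rho=0$ and $\Sigma=0$. The balls with $i\ne0$ contribute a negligible multiple of $\mathcal M$. On $\BB(0)$ we have $F\le e^{-\UU_+}$, by \eqref{eq:twopoint} with $z=0$. The estimate on the central slab then shows that $\BB(0)\setminus\mathcal C$ contributes negligibly too.
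\end{proof}

\begin{corollary}[Good matrices]\label{cor:good}
If $Y$ is good and $k\ge1$, then $Z(Y)/M(Y)-1$ is negligible and $\mu_Y$ is tame. Up to negligible errors, the second and fourth cumulant tensors of $\mu_Y$ are $\Phi_2$ and $-\Phi_4$. The assertions about $\mu_Y$ also hold for $k=0$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:fourier} to a monomial $\phi$ of degree at most $R$. The integrand is at most $2^{R/2}F(Y^\top\theta)$ in modulus. On $\mathcal C$ it equals $\phi(-i\nabla)e^{-\UU}$ evaluated at $Y^\top\theta$. The complement of $\mathcal C$ is negligible for the true integral by Proposition~\ref{prop:compare}. It is negligible for the model by \eqref{eq:escape} and Lemma~\ref{lem:tools}(ii) applied to $|h|$. Thus, up to a negligible error,
\[
\E[\phi(x)\one_{Yx=0}]/M(Y)=\big(\phi(-i\nabla)e^{-\Phi}\big)(0).
\]
So the cumulants of order at most $R$ agree with those of the formal characteristic function $e^{-\Phi}$, up to negligible errors, and Lemma~\ref{lem:tame} applies. For $k=0$ the agreement is exact.
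\end{proof}

\subsection{Almost all matrices are good}

The next estimate allows polynomial losses, but it applies to matrices that are not good.

\begin{lemma}[Weighted extensions]\label{lem:weighted}
Let $Y\in\HH_k$ be regular with $\rho(Y)\le\rho$, and let $L\subset\R^m$ be a subspace of dimension at most $\rho$. For $0\le\beta\le\alpha m$ and uniform $x$,
\[
\frac1{M(Y)}\,\E\Big[\one_{Yx=0}\Big(\frac{p(x)}{\bar p_k}\Big)^\beta e^{|P_Lx|^2/24}\Big]\le m^{C(\rho+1)} .
\]
\end{lemma}

\begin{proof}
Let $k\ge1$, and let $\tilde\mu$ give mass $2^{-m}/(m^{2\rho+1}M(Y))$ to each sign vector in $V^\perp$. For real $z$ and $h$,
\[
|\cosh(z+ih)|^2=\cos^2h+\sinh^2z\le f(h)^2\cosh2z\le f(h)^2e^{2z^2}.
\]
By \eqref{eq:fourier} and \eqref{eq:compare} with $\Sigma=0$, we get $\int e^{\ip zx}d\tilde\mu\le e^{|z|^2}$ for $z\in\R^m$. Averaging over $z\sim N(0,P_L/4)$ gives
\begin{equation}\label{eq:w1}
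\int e^{|P_Lx|^2/8}d\tilde\mu\le2^{\rho/2}.
\end{equation}

Let $v=\Phi_2[x^2]\in[m/2,2m]$. For $x\in V^\perp$ and $b$ as in Lemma~\ref{lem:smooth}, we have $e^{-\lambda v/2}=\E_be^{i\ip bx}$. So \eqref{eq:fourier}, \eqref{eq:compare} and that lemma give $\int e^{-\lambda v/2}d\tilde\mu\le2e^{-\lambda\gamma m/2}$ for $\lambda\le12\alpha$.

Suppose $\beta>0$ and put $\beta'=3\beta/2$. By Markov's inequality, the range $\lambda\le8\beta'/m$ carries at least half of $\int_0^\infty\lambda^{\beta'-1}e^{-\lambda v/2}d\lambda$. This integral is a constant times $v^{-\beta'}$. Integrating the preceding bound over that range yields
\begin{equation}\label{eq:w2}
\int v^{-3\beta/2}d\tilde\mu\le4(\gamma m)^{-3\beta/2},
\end{equation}
which also holds for $\beta=0$.

Finally, \eqref{eq:hess} and \eqref{eq:p} give $p(x)\le4(2\pi v)^{-1/2}e^{\Xi}$, where
\[
\Xi=C\int\big|\Phi(\tau x)-\tfrac12v\tau^2\big|\,e^{-\sigma^2/4}d\sigma .
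\]
By Taylor's formula and Lemma~\ref{lem:quartic}, $\|\Xi\|_{L^q(\tilde\mu)}\le C(q+\log m)/m$. Using $(q+\log m)^q/q!\le me^q$ in the exponential series, we find
\begin{equation}\label{eq:w3}
\int e^{3\beta\Xi}d\tilde\mu\le2m .
\end{equation}
H\"older's inequality applied to \eqref{eq:w1}--\eqref{eq:w3}, together with \eqref{eq:pbar}, proves the lemma. For $k=0$ take $\tilde\mu$ uniform. Then $v=m$, and the same argument applies.
\end{proof}

Put $\ell_n=\log(N_{n,m}/B_{n,m})$, with $N_{0,m}=B_{0,m}=1$, so that $\ell_0=\ell_1=0$. For $Y\in\HH_n$ let $p_l$ be the value of \eqref{eq:p} for the matrix $Y_l$ and the row $y_{l+1}$. Then
\begin{equation}\label{eq:product}
M(Y_k)=\tfrac12\prod_{l<k}p_l,\qquad
2^{nm}\prod_{k=1}^{n-1}M(Y_k)=B_{n,m}\prod_{l=0}^{n-1}\Big(\frac{p_l}{\bar p_l}\Big)^{n-1-l}.
\end{equation}

\begin{proposition}[Typical matrices]\label{prop:typical}
Suppose $\ell_{n-1}\le1$ and $\ell_n\ge-1$. For a uniform $Y\in\HH_n$, with probability at least $1-e^{-cm}$ all the matrices $Y_l$ and $Y^{(a)}$ are good.
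\end{proposition}

\begin{proof}
By exchangeability of the rows it suffices to treat the $Y_l$. If some $Y_l$ is not regular, then some row is exceptional for a matrix formed from other rows. By Lemma~\ref{lem:exc}, this happens for at most $n^2e^{-cm}2^mN_{n-1,m}$ matrices. The hypotheses give $2^mN_{n-1,m}/N_{n,m}\le e^2m^n\le e^{2+m/C_0}$, so this event has probability at most $e^{-cm}$.

It remains to count the matrices with all $Y_l$ regular and $\rho(Y)=\rho\ge1$. Let $\mathcal Z$ be the union of $\frac12$-nets of the unit spheres of all coordinate subspaces of dimension $\lfloor\kappa m\rfloor$. We may take $|\mathcal Z|\le e^{\delta_0m/200}$. The row space contains orthonormal vectors $h_1,\dots,h_\rho$ with $\ip{h_i}{z_i}^2\ge\delta_0/4$ for some $z_i\in\mathcal Z$. If $L$ is the span of the $z_i$, then
\[
\sum_a|P_Ly_a|^2=m\tr(P_L\Pi)\ge m\sum_i|P_Lh_i|^2\ge\delta_0\rho m/4 .
\]
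For this $L$, the identity \eqref{eq:product} gives
\[
\frac{e^{\delta_0\rho m/96}}{B_{n,m}}\le\prod_{l=0}^{n-1}\frac{2^{-m}}{M(Y_l)}\Big(\frac{p_l}{\bar p_l}\Big)^{n-1-l}e^{|P_Ly_{l+1}|^2/24}.
\]
Fix $L$, and sum the right side over $y_n,y_{n-1},\dots,y_1$ in turn. At each step $Y_l$ is regular and $\rho(Y_l)\le\rho$, so Lemma~\ref{lem:weighted} applies. There are at most $|\mathcal Z|^\rho$ choices of $L$. The number of matrices in question is therefore at most
\[
e^{\delta_0\rho m(1/200-1/96)}\,m^{Cn(\rho+1)}B_{n,m}\le e^{-c\rho m}B_{n,m}.
\]
Sum over $\rho\ge1$ and use $\ell_n\ge-1$.
\end{proof}

\section{Proof of main theorem}\label{sec:main}

In the next two lemmas we assume $\ell_{n-1}\le1$ and $\ell_n\ge-1$, and $Y$ is uniform in $\HH_n$. A subscript $l$ refers to $Y_l$.

Given $Y^{(a)}$, the row $y_a$ has law $\mu_{Y^{(a)}}$. When $Y^{(a)}$ is good, this law is tame. For $a>l$ it is also supported in $V_l^\perp$. So Lemma~\ref{lem:generic}, applied conditionally on $Y^{(l+1)}$, lets us replace $O_*$ by $O$ when taking expectations in Proposition~\ref{prop:step}. All the quantities involved are bounded by $m^C$. By Proposition~\ref{prop:typical}, matrices that are not good contribute negligibly, and we omit these errors.

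For $a>l$ put $\Theta_{l,a}=y_ay_a^\top-\gamma_lQ_l$. By exchangeability, $\bar\Theta_l=\E[\Theta_{l,a}\mid Y_l]$ does not depend on $a$.

\begin{lemma}[The discrepancies stay small]\label{lem:small}
For $0\le l\le n-1$ we have $\E\big(|K_l|^2+\delta_l^2+m|\bar\Theta_l|^2\big)=O(1)$.
\end{lemma}

\begin{proof}
Let $X_l=\E(|K_l|^2+\delta_l^2)$ and $X=1+\max_{l\le n-1}X_l$. Fix $a>l$, let $\Delta^{(a)}$ be the tensor $\Delta$ of $Y^{(a)}$, and put $\hat\gamma=\gamma_{n-1}$. Exchangeability gives $\E|\Delta^{(a)}|^2\le X/m$. By Corollary~\ref{cor:good},
\[
\E[y_ay_a^\top\mid Y^{(a)}]=\hat\gamma\Big(Q_l-\frac1m\sum_{a'>l,\,a'\ne a}y_{a'}y_{a'}^\top\Big)+\Delta^{(a)}.
\]
Since $\hat\gamma-\gamma_l=\hat\gamma\gamma_l(n-1-l)/m$, this can be rewritten as
\begin{equation}\label{eq:exch}
\E[\Theta_{l,a}\mid Y^{(a)}]=\Delta^{(a)}-\frac{\hat\gamma}m\sum_{a'>l,\,a'\ne a}\Theta_{l,a'} .
\end{equation}
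Conditioning on $Y_l$ gives $(1+\hat\gamma(n-1-l)/m)\bar\Theta_l=\E[\Delta^{(a)}\mid Y_l]$. Hence $m\E|\bar\Theta_l|^2\le CX$.

Next contract \eqref{eq:exch} with the tame tensor $K_l$. By Lemma~\ref{lem:poly}, $K_l[\Theta_{l,a}]$ differs from its conditional mean given $Y^{(a)}$ by $O(|K_l|)$ in conditional $L^2$ norm. The tensors $K_l[\Theta_{l,a'}]$ all have the same law, so
\[
\|K_l[\Theta_{l,a}]\|_{L^2}\le C\|K_l\|_{L^2}+C\|\Delta^{(a)}\|_{L^2}+2\alpha\|K_l[\Theta_{l,a}]\|_{L^2}.
\]
Thus $\E|K_l[\Theta_{l,a}]|^2\le CX$.

Now take expectations in \eqref{eq:Kstep} and \eqref{eq:Dstep}. In the two terms linear in $\Theta$ we may replace $\Theta$ by $\bar\Theta_l$. By tameness these terms are at most $Cm^{-1}\E|K_l||\bar\Theta_l|$ and $C\E|\Delta_l||\bar\Theta_l|$, and both are $O(X/m)$. Therefore $X_{l+1}\le X_l+CX/m$. As $X_0=0$, we get $X\le1+C\alpha X$, and so $X\le2$.
\end{proof}

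Let $\bar\mu_l$ be the conditional law of $y_{l+1}$ given $Y_l$. It differs from $\mu_{Y_l}$, because rows with more completions receive more weight. Define
\[
I_l=\E\,\mathrm{KL}(\bar\mu_l\,\|\,\mu_{Y_l})\ge0,\qquad e_l=\E\log(p_l/\bar p_l),
\]
where KL denotes relative entropy.

\begin{lemma}[Mean of one factor]\label{lem:mean}
For $0\le l\le n-1$ we have $|e_l|\le Cm^{-2}+CI_l/m$.
\end{lemma}

\begin{proof}
Drop the subscript $l$ from the tensors, and put $y=y_{l+1}$ and $w=\Phi_4[y^4]$. By Lemmas~\ref{lem:diag} and~\ref{lem:small}, $\E\Delta[y^2]=\E\ip\Delta{\bar\Theta}=O(1/m)$. Comparing \eqref{eq:logp} with \eqref{eq:pbar}, it remains to prove
\begin{equation}\label{eq:goal}
\E w=(6\gamma^3-4\gamma^4)m+O(1+mI_l).
\end{equation}

First let $Y_l$ be good and $\mu=\mu_{Y_l}$. Corollary~\ref{cor:good} gives $\E_\mu w=3\Phi_4[\Phi_2,\Phi_2]-|\Phi_4|^2$. Expand $\Phi_2=\gamma Q+\Delta$. By Lemma~\ref{lem:diag} and tameness,
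\[
\Phi_4[\Phi_2,\Phi_2]=2\gamma^2\tr\Phi_2^2+4\gamma\ip{\Phi_2^2}\Delta+O(|\Delta|^2)=2\gamma^3m+O(|\Delta|^2).
\]
The last claim of Lemma~\ref{lem:diag} then gives
\begin{equation}\label{eq:meanmu}
\E_\mu w=(6\gamma^3-4\gamma^4)m+O(|K|^2+|\Delta|^2).
\end{equation}

We transfer this to $\bar\mu_l$. Under any tame law, the mean of $w$ is $O(m)$. By Lemma~\ref{lem:poly}, $w$ deviates from its mean by $O(\sqrt m)$ in $L^4$. So, for a large constant $C_2$, the truncation $\tilde w=w\one_{|w|\le C_2m}$ has variance $O(m)$, and the mean of $|w-\tilde w|$ is $O(1)$. This applies both to $\mu$ and to the law of $y$ given $Y^{(l+1)}$.

Put $\phi=\pm(\tilde w-\E_\mu\tilde w)/(2C_2m)$. Then $|\phi|\le1$, and the variational inequality for relative entropy gives
\[
\E_{\bar\mu_l}\phi\le\mathrm{KL}(\bar\mu_l\|\mu)+\log\E_\mu e^\phi\le\mathrm{KL}(\bar\mu_l\|\mu)+\E_\mu\phi^2\le\mathrm{KL}(\bar\mu_l\|\mu)+C/m .
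\]
Use both signs and average over $Y_l$. With \eqref{eq:meanmu} and Lemma~\ref{lem:small}, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $m$. We use induction on $n\le\alpha m$, maintaining the hypotheses $\ell_{n-1}\le1$ and $\ell_n\ge-1$, which hold for $n=1$. Let $I=\sum_{l<n}I_l$ and $\ell_n^-=\max(-\ell_n,0)$.

The law $\mu_{Y_l}$ is uniform on $2^mZ(Y_l)$ points. The chain rule for entropy therefore gives
\[
\log N_{n,m}=\sum_{l=0}^{n-1}\E\log\big(2^mZ(Y_l)\big)-I .
\]
Here $Z(Y_0)=1$ and $2^{-m}\le Z(Y_l)\le1$. By Corollary~\ref{cor:good} and Proposition~\ref{prop:typical}, for $l\ge1$ we may replace $Z(Y_l)$ by $M(Y_l)$ with negligible error. Then \eqref{eq:product} and Lemma~\ref{lem:mean} give
\[
|\ell_n+I|\le\sum_{l<n}(n-1-l)|e_l|+O(m^{-3})\le C\frac{n^2}{m^2}+C\frac nm I .
\]
Since $Cn/m\le1/2$, we conclude that
\begin{equation}\label{eq:upper}
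\ell_n\le C\frac{n^2}{m^2},\qquad I\le2\ell_n^-+C\frac{n^2}{m^2}.
\end{equation}

For the lower bound, use $N_{n+1,m}=2^mN_{n,m}\E Z(Y)$. Restrict the expectation to good $Y$, replace $Z$ by $M$, and apply Jensen's inequality. Since $|\log M(Y)|=O(m)$, removing the restriction again has a negligible effect. By \eqref{eq:product} and Lemma~\ref{lem:mean},
\[
\ell_{n+1}\ge\ell_n+\sum_{l<n}e_l-O(m^{-3})\ge\ell_n-C\frac n{m^2}-C\frac Im .
\]
With \eqref{eq:upper} this gives $\ell_{n+1}^-\le(1+C/m)\ell_n^-+Cn/m^2$. Iterating from $\ell_1^-=0$ yields $\ell_{n+1}^-\le C(n+1)^2/m^2$.

The constants do not depend on $C_0$. So for large $C_0$ we have $\ell_n\le1$ and $\ell_{n+1}\ge-1$, and the induction continues. Hence $\ell_n=O(n^2/m^2)$ for all $n\le\alpha m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:expand} and Proposition~\ref{prop:sharp}]
For $m\ge2n$, formula \eqref{eq:pbar} gives
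\[
\log\frac{B_{n,m}}{A_{n,m}}=\sum_{l=0}^{n-2}(n-1-l)\Big(\frac12\log\Big(1-\frac lm\Big)-\frac3{4(m-l)}+\frac m{2(m-l)^2}\Big)+O\Big(\frac{n^2}{m^2}\Big).
\]
The expression in large parentheses equals $-\frac l{2m}-\frac1{4m}-\frac{l^2}{4m^2}+O(\frac l{m^2}+\frac{l^3}{m^3})$. Summing and applying Theorem~\ref{thm:main} proves the corollary.

The same formula gives $\log_2B_{n,m}=nm-\frac d2\log_2m+O(n^2)$. In the range of Proposition~\ref{prop:sharp} this is at most $-\eta n^2\log_2n+O(n^2)$, so $B_{n,m}\to0$. Since $N_{n,m}$ is an integer, the ratio $N_{n,m}/B_{n,m}$ is either zero or at least $1/B_{n,m}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} R. Adamczak and P. Wolff, Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order, \emph{Probab. Theory Related Fields} 162 (2015).
\bibitem{Ban} W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, \emph{Math. Ann.} 296 (1993).
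\bibitem{DK} A. Dalalyan and A. Karagulyan, User-friendly guarantees for the Langevin Monte Carlo with inaccurate gradient, \emph{Stochastic Process. Appl.} 129 (2019).
\bibitem{Dav} D. Davis, Counting partial Hadamard matrices in the cubic regime, arXiv:2603.30013.
\bibitem{DL} W. de Launey and D. A. Levin, A Fourier-analytic approach to counting partial Hadamard matrices, arXiv:1003.4003.
\bibitem{FJZ} A. Ferber, V. Jain and Y. Zhao, On the number of Hadamard matrices via anti-concentration, arXiv:1808.07222.
\bibitem{GS} L. Giraitis and D. Surgailis, Multivariate Appell polynomials and the central limit theorem, in \emph{Dependence in Probability and Statistics}, Birkh\"auser, 1986.
\bibitem{Hal} G. Hal\'asz, Estimates for the concentration function of combinatorial number theory and probability, \emph{Period. Math. Hungar.} 8 (1977).
\bibitem{Hor} K. J. Horadam, \emph{Hadamard Matrices and Their Applications}, Princeton University Press, 2007.
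\bibitem{HJ} R. A. Horn and C. R. Johnson, \emph{Topics in Matrix Analysis}, Cambridge University Press, 1991.
\bibitem{KLP} G. Kuperberg, S. Lovett and R. Peled, Probabilistic existence of regular combinatorial structures, arXiv:1302.4295.
\bibitem{Led} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, 2001.
\bibitem{MG} L. Mackey and J. Gorham, Multivariate Stein factors for a class of strongly log-concave distributions, arXiv:1512.07392.
\bibitem{Mon} A. M. Montgomery, An asymptotic formula for the number of balanced incomplete block design incidence matrices, arXiv:1407.4552.
\bibitem{Rad} J. Radhakrishnan, An entropy proof of Bregman's theorem, \emph{J. Combin. Theory Ser. A} 77 (1997).
\bibitem{You} C. Young, An asymptotic form of the Hadamard conjecture, arXiv:2612.12372.
\end{thebibliography}

\end{document}
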